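\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Classification of compact symplectic manifolds with a complete non-flat Ricci-type connection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a compact symplectic manifold of dimension $2n$ ($n\geq2$, $n\neq3$) with a complete non-flat connection of Ricci-type is a complex projective space, a quotient of the complex ball, or the twistor space of a compact quaternionic hyperbolic manifold. In particular, the dimension and the fundamental group determine the connection. In dimension $6$ there is one further family, which comes from anti-de Sitter geometry and is not rigid.

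The main step is a global rigidity theorem for pseudo-K\"ahler space forms: if $p\geq3$ and a discrete subgroup of $PU(p,2)$ acts properly and cocompactly on $SU(p,2)/U(p,1)$, then $p$ is even and the subgroup is a uniform lattice in a conjugate of $PSp(p/2,1)$. The proof rests on the polynomial convexity of the limit set.
\end{abstract}

\section{Introduction}

Let $(M,\omega)$ be a connected symplectic manifold of dimension $2n\geq4$ and let $\nabla$ be a torsion free connection with $\nabla\omega=0$. Under the symplectic group, the curvature of $\nabla$ has two irreducible components. One of them is built from $\omega$ and the Ricci tensor, and $\nabla$ is {\bf of Ricci-type} when the other one vanishes. We call $\nabla$ complete when its geodesics are defined for all time.

Cahen, Gutt and Schwachh\"ofer \cite{CGS} found all the local models of these connections. One of their reasons for imposing a curvature condition was that it might make the connection rigid on a compact manifold. The only compact simply connected example is $P_n(\C)$ \cite{CS}. We are concerned here with arbitrary fundamental groups.

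Among the models of \cite{CGS} are the symmetric spaces
$$
X_{p,q}=U(p,q)/\bigl(U(p,q-1)\times U(1)\bigr),\qquad p+q=n+1,\quad q\geq1 .
$$
The space $X_{p,q}$ consists of the negative lines for a Hermitian form of signature $(p,q)$. It is pseudo-K\"ahler, with constant nonzero holomorphic sectional curvature. It is $P_n(\C)$ for $p=0$ and the ball for $q=1$. In the other cases the isotropy group is not compact, and the following facts are known about compact quotients.

\smallskip
\noindent - The space $X_{2m,2}=Sp(m,1)/(Sp(m)\times U(1))$ is the twistor space of quaternionic hyperbolic space. Uniform lattices of $Sp(m,1)$ therefore give compact quotients, which are called standard; they go back to Kulkarni \cite{Ku}. For $m\geq2$ they are locally rigid \cite{Ko,KK}.

\noindent - A conjecture of Kobayashi (see \cite{KMT}) predicts that no other signature occurs. Kassel, Morita and Tholozan \cite{KMT} proved that $p$ must be divisible by an explicit integer depending on $q$. This leaves infinitely many values of $p$ for each $q\geq3$. In the parallel problem over the reals, the first case left open in \cite{KMT} has recently been excluded \cite{H42}.

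\noindent - Kassel and Tholozan \cite{KT} proved that the group of any compact quotient is an Anosov subgroup. For $X_{2,2}=SO_0(4,2)/U(2,1)$ they deduced that the subgroups of $SO_0(4,2)$ which occur are the discrete ones acting cocompactly on a convex spacelike hypersurface of $5$-dimensional anti-de Sitter space. Some of these have nontrivial deformations, and some are not deformations of lattices \cite{MST}.

\smallskip
In this paper we prove that for $p\geq3$ \emph{every} compact quotient of $X_{p,2}$ is standard (Theorem \ref{rigid}). We deduce (Theorem \ref{class}) that, up to a constant factor in $\omega$, the compact manifolds with a complete non-flat Ricci-type connection are exactly:

\smallskip
\noindent - the space $P_n(\C)$;

\noindent - the compact quotients of the complex ball;

\noindent - the twistor spaces of compact quaternionic hyperbolic manifolds;

\noindent - in dimension $6$, the quotients of $X_{2,2}$ just described.

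\smallskip
\noindent Thus these connections obey Mostow rigidity in every dimension except $6$, and Kobayashi's conjecture holds for all the spaces $X_{p,q}$. Completeness is an assumption in these statements, and we do not classify the flat connections.

Section \ref{curv} reduces the problem to the spaces $X_{p,q}$, and Section \ref{limit} to $q=2$. The limit set of the group is then a topological sphere $S^{2p-1}$ in the space $\C^{2p}$ of $p\times2$ matrices. We show in Section \ref{convex} that it is polynomially convex. Its top cohomology class is therefore represented by a holomorphic form, and in Section \ref{series} this forces a certain Poincar\'e series to diverge. In Section \ref{measures} we compare this divergence with a volume estimate and find that the two largest singular values of the elements of the group have bounded ratio. This identifies the Zariski closure of the group (Section \ref{final}).

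Several of these ideas have precedents. Grauert's theorem has been used to find Stein quotients of the ball \cite{DK2,Sa}. Kapovich \cite{Ka} bounded critical exponents from below by homological dimension. Shadows were compared with Lebesgue measure, for Lipschitz limit sets, in \cite{PSW}. Our obstruction to $q\geq3$ refines the one in \cite{KMT}: a sphere bundle shown there to be fibre homotopically trivial turns out to be topologically trivial.

\section{The curvature of a Ricci-type connection on a compact manifold}\label{curv}

Let $\nabla$ be of Ricci-type and write its Ricci tensor as $\omega(\cdot,\rho\,\cdot)$. We use three results from \cite[Sections 2--6]{CGS}.

\smallskip
\noindent - There are a vector field $u$ and a function $f$ with
\begin{equation}\label{du}
\nabla u=-\frac{2n+1}{2(n+1)}\rho^2+f\,\mathrm{Id}.
\end{equation}

\noindent - The symplectic vector bundle $(E,\Omega')=\R e_0\oplus\R e_{0'}\oplus TM$ has a connection which preserves $\Omega'$ and has curvature $-2\,\omega\otimes A$. Here $A$ is a parallel section of $sp(E)$ of the form
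\begin{equation}\label{A}
A=\begin{pmatrix}0&a&*\\1&0&0\\0&*&-\frac{\rho}{2(n+1)}\end{pmatrix},
\qquad a=\frac{f}{2(n+1)(2n+1)} .
\end{equation}

\noindent - Locally, $(M,\omega,\nabla)$ is the reduction of $\Sigma_A=\{x\in\R^{2n+2}\mid\Omega'(x,Ax)=1\}$ by the flow $\exp tA$. At the image of $x$, the tangent space is $\{x,Ax\}^\perp$, the vectors $e_0,e_{0'}$ are $x,Ax$, and $a=\Omega'(A^2x,Ax)$.

\begin{lemma}\label{ss}
If $M$ is compact and $\nabla$ is not flat, then $A$ is semisimple with purely imaginary eigenvalues.
\end{lemma}

\begin{proof}
We use only that $\omega^n$ is not exact. The eigenvalues with positive real part define a parallel real subbundle of $E$. If it were nonzero, its determinant would be a real line bundle whose curvature is a nonzero constant multiple of $\omega$, and $\omega$ would be exact. The spectrum of $A$ is symmetric about $0$, so it is imaginary.

Let $A=S+N$ be the Jordan decomposition. Suppose that $N\neq0$ on one of the symplectic subbundles $E'=\Ker(S^2+\lambda^2)$, and work inside $E'$. Let $j\geq1$ be maximal with $N^j\neq0$. The bundle $W=E'/\Ker N^j$ has curvature $-2\,\omega\otimes S$. It carries the parallel nondegenerate form $b(e,e')=\Omega'(e,N^je')$, which is symmetric for odd $j$ and skew for even $j$. Choose a splitting $\sigma:W\to E'$ commuting with $S$. Then $\nabla\sigma$ takes values in $\Ker N^j$, and $d^\nabla\nabla\sigma=-2\,\omega\otimes N\sigma$. Put
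$$
\theta(e,e')=\Omega'\bigl(\sigma e,N^{j-1}(\nabla\sigma)e'\bigr),\qquad
\beta(e,e')=\Omega'\bigl((\nabla\sigma)e\wedge N^{j-1}(\nabla\sigma)e'\bigr).
$$
These forms have values in the polynomials on $W\oplus W$ invariant under $\exp tS$, which make up a flat bundle of algebras. We have $d\theta=\beta-2b\,\omega$, so $2^nb^n\omega^n$ is cohomologous to $\beta^n$.

The rank $r$ of $\Omega'(\cdot,N^{j-1}\cdot)$ on $\Ker N^j$ is the number of Jordan blocks of size $j$. If $j\geq2$, then $jr+j+1\leq2n+2$ gives $r<n$. As $\beta(e,e')$ is a sum of $r$ decomposable forms, $\beta^n=0$. If $j=1$, we restrict all polynomials to $e=e'$. The form $\beta(e,e)$ has rank at most $r=\rk E'-2\rk N$, so again $\beta^n=0$, unless $E'=E$ and $\rk N=1$.

The automorphism group of $b$ is reductive, so there is a parallel linear form on the polynomials of degree $2n$ which equals $1$ on $b^n$. Hence $\beta^n=0$ would make $\omega^n$ exact. We are left with $E'=E$ and $\rk N=1$. Then $\lambda=0$, since otherwise $N$ commutes with the complex structure $S/\lambda$ and has even rank. So $A$ has rank one, and (\ref{A}) gives $\rho=0$. This means that $\nabla$ is flat.
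\end{proof}

\begin{prop}\label{model}
If $M$ is compact and $\nabla$ is not flat, then $A^2=-\lambda^2I$ for some $\lambda>0$. If $\nabla$ is also complete then, up to a constant factor in $\omega$, $M$ is the quotient of some $X_{p,q}$ by a discrete subgroup of $PU(p,q)$.
\end{prop}

\begin{proof}
Write $\R^{2n+2}=\Ker A\oplus\bigoplus_{\lambda>0}V_\lambda$, with $A^2=-\lambda^2$ on $V_\lambda\neq0$. Let $A_\lambda$ be equal to $A$ on $V_\lambda$ and to $0$ on the other summands. It is a polynomial in $A$, so $H_\lambda=\Omega'(e_0,A_\lambda e_0)$ is a function on $M$. In a local model, $H_\lambda=\Omega'(x,A_\lambda x)$. Up to a universal constant, its Hamiltonian vector field is the affine vector field $T_\lambda$ induced by $\exp tA_\lambda$, which is therefore defined on all of $M$. At a critical point of $H_\lambda$, the vector $A_\lambda x$ is a multiple of $Ax$. So either $A_\lambda x=0$ and $H_\lambda=0$, or $x\in V_\lambda\oplus\Ker A$ and $H_\lambda=1$.

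Suppose that two distinct values $\lambda,\lambda'$ occur. The critical points of $H_\lambda$ then lie in two proper subspaces, so $H_\lambda$ is not constant. It reaches its maximum at a point $m_\lambda$ where $x\in V_\lambda\oplus\Ker A$. Define $m_{\lambda'}$ in the same way. The flow of $T_{\lambda'}$ fixes $m_\lambda$, with differential $\exp tA_{\lambda'}$. Being affine, it is the identity of $M$ at time $2\pi/\lambda'$. The same flow is induced by $A_{\lambda'}-A$, so it fixes $m_{\lambda'}$ and acts by $\exp(-tA)$ on the subspace $V_\lambda$ of the tangent space there. Thus $\lambda/\lambda'$ is an integer. By symmetry so is $\lambda'/\lambda$, a contradiction.

Hence $A^3=-\lambda^2A$ and $a=-\lambda^2$. From (\ref{du}) and (\ref{A}),
$$
\frac{-\operatorname{div}u}{2(n+1)(2n+1)}=\tr A^2-(2n+2)a=\lambda^2\dim\Ker A .
$$
Integration over $M$ gives $\Ker A=0$.

For $A^2=-\lambda^2I$ the reduced space is a simply connected symmetric space $X_{p,q}$ \cite[Section 7]{CGS}. If $\nabla$ is complete, this space is the universal cover of $M$. The deck transformations preserve $\omega$ and $\rho$, hence the complex structure and the metric. They belong to $PU(p,q)$, since this group is transitive on unitary frames.
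\end{proof}

\section{Some properties of the limit set of a compact quotient}\label{limit}

Assume from now on that $p\geq1$ and $q\geq2$. Give $V=\C^p\oplus\C^q$ the Hermitian form $|x|^2-|v|^2$, and write $X=X_{p,q}$. Let $\Gamma\subset SU(p,q)$ be a torsion free discrete subgroup acting properly and cocompactly on $X$. By Selberg's lemma, every compact quotient of $X$ is finitely covered by such a $\Gamma\backslash X$. The group $\Gamma$ is infinite. We have $p\geq q$, since otherwise the compact set $P(\C^q)\subset X$ would meet all its translates.

We identify a $p\times q$ matrix $Z$ with its graph $\{(Zv,v)\}\subset V$. The negative $q$-planes form the bounded convex domain $D=\{\|Z\|<1\}$, and the isotropic $q$-planes are given by $Z^*Z=I$. An element $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of $U(p,q)$ acts by
$$
gZ=(aZ+b)(cZ+d)^{-1},
$$
and this map is holomorphic near $\overline D$.

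Let $(f_i)$ and $(e_i)$ be the standard bases of $\C^p$ and $\C^q$. The Cartan decomposition reads $g=k\,a_\mu k'$, with $k,k'\in U(p)\times U(q)$ and $\mu_1(g)\geq\dots\geq\mu_q(g)\geq0$. Here $a_\mu$ multiplies $e_i\pm f_i$ by $e^{\pm\mu_i}$ for $i\leq q$ and fixes the other $f_i$. When $\mu_q>0$, let $U(g)$ be the isotropic plane spanned by the vectors $k(e_i+f_i)$. Put $\mu_i=0$ for $i>q$. The differential of $g$ at $0\in D$ has the complex singular values
\begin{equation}\label{sing}
(\cosh\mu_i\,\cosh\mu_j)^{-1},\qquad 1\leq i\leq p,\quad1\leq j\leq q .
\end{equation}
The same holds, up to bounded factors, on any compact subset of $D$. In particular, $gZ-U(g)\to0$ uniformly on compact subsets of $D$ when $\mu_q(g)\to\infty$.

The next statement combines \cite[Theorems 1.5 and 1.11]{KT} with the basic properties of the boundary map of an Anosov subgroup \cite{GGKW,BPS}. We write $|\gamma|$ for the word length.

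\begin{theorem}[Kassel--Tholozan]\label{KT}
The group $\Gamma$ is word hyperbolic, and $\mu_q(\gamma)\geq c|\gamma|-c'$ for some $c,c'>0$. Its boundary $\partial\Gamma$ is equivariantly homeomorphic to a compact set $\Lambda$ of isotropic $q$-planes, any two of which intersect trivially. If $\gamma_j\to\xi\in\partial\Gamma=\Lambda$, then $U(\gamma_j)\to\xi$.
\end{theorem}

\begin{lemma}\label{fib}
Every null line of $V$ lies in exactly one $\xi\in\Lambda$. For every unit vector $v\in\C^q$, the map $\xi\mapsto\xi v$ is a homeomorphism from $\Lambda$ onto $S^{2p-1}$.
\end{lemma}

\begin{proof}
By cocompactness, a null line is a limit of lines $\gamma_jL_j$, with $L_j$ in a compact subset of $X$ and $|\gamma_j|\to\infty$. Choose planes $Z_j\supset L_j$ in a compact subset of $D$. Along a subsequence, $\gamma_jZ_j$ tends to some $\xi\in\Lambda$, and $\xi$ contains the given line. Uniqueness is part of Theorem \ref{KT}. Applied to the lines $\C(x,v)$ with $|x|=1$, this shows that the continuous map $\xi\mapsto\xi v$ is bijective.
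\end{proof}

In particular $\Gamma$ is not elementary, so it acts minimally on $\Lambda$.

\begin{prop}\label{pont}
One has $q=2$, and the complex manifold $Y=\Gamma\backslash D$ contains no compact analytic subset of positive dimension.
\end{prop}

\begin{proof}
Let $E^-$ and $E^+$ be the bundles over $Y$ with fibres $Z$ and $Z^\perp$. Their sum is flat, so $c_1(E^+)=-c_1(E^-)$ in rational cohomology. Let $L$ be the tautological line bundle over $P(E^-)$, and let $t=c_1(L^*)$.

For a line $L\subset Z$, the unit sphere of $\Hom(L,Z^\perp)$ is the set of null lines of $L\oplus Z^\perp$. Each $\xi\in\Lambda$ is a graph over $Z$, so it contains exactly one of these lines. By Lemma \ref{fib}, the sphere is thus identified with $\Lambda$, continuously in $(Z,L)$ and equivariantly. It follows that $\Hom(L,E^+)$, as a topological $\R^{2p}$-bundle, is pulled back from $Y$: it comes from the flat bundle whose fibre is the open cone on $\Lambda$.

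Rational Pontryagin classes extend to characteristic classes of topological $\R^{2p}$-bundles \cite{No,KS}. So the class
$$
p_1\bigl(\Hom(L,E^+)\bigr)=p\,t^2+2\,t\,c_1(E^+)+p_1(E^+)
$$
comes from $Y$. Now $H^*(P(E^-);\Q)$ is free over $H^*(Y;\Q)$, with basis $1,t,\dots,t^{q-1}$. This excludes $q\geq3$. For $q=2$ we have $t^2=-c_1(E^-)t-c_2(E^-)$, and the coefficient of $t$ gives $(p+2)c_1(E^-)=0$.

The class $c_1(E^-)$ is represented by a nonzero multiple of the K\"ahler form $-i\partial\bar\partial\log\det(I-Z^*Z)$. This form is therefore exact on $Y$, and the last assertion follows from Stokes' theorem.
\end{proof}

From now on $q=2$. We put
$$
\ell(g)=\mu_1(g)+\mu_2(g)=\log\|{\textstyle\bigwedge^2}g\|,\qquad\kappa(g)=\mu_1(g)-\mu_2(g).
$$
Both functions change by a bounded amount when $g$ is multiplied on either side by a fixed element. For isotropic planes $\xi,\eta$, let $J(g,\xi)=|\det(c\xi+d)|$; this is the norm of $\bigwedge^2g$ on the line $\bigwedge^2\xi$. Let also $\tau(\xi,\eta)=\frac14|\det(I-\eta^*\xi)|$, which is positive exactly when $\xi\cap\eta=0$. The component of a unit vector of $\bigwedge^2\xi$ along the direction most expanded by $\bigwedge^2g$ has modulus $\tau(\xi,U(g^{-1}))$. Hence
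\begin{equation}\label{J}
e^{\ell(g)}\,\tau\bigl(\xi,U(g^{-1})\bigr)\leq J(g,\xi)\leq e^{\ell(g)} .
\end{equation}
Taking $\xi=U(w)$ gives $\ell(gw)\geq\ell(g)+\ell(w)+\log\tau(U(w),U(g^{-1}))$. We also have $\mu_2(gw)\leq\mu_1(g)+\mu_2(w)$ and $\kappa=\ell-2\mu_2$. Therefore
\begin{equation}\label{weyl}
\kappa(w)\leq\kappa(g)+\kappa(gw)-\log\tau\bigl(U(w),U(g^{-1})\bigr).
\end{equation}

Let $(\cdot\,|\,\cdot)$ be the Gromov product on $\Gamma\cup\Lambda$, and give $\Lambda$ a visual metric, comparable to $e^{-\epsilon(\xi|\eta)}$. For a large constant $r$, define
$$
\Lambda_\gamma=\{\xi\in\Lambda\mid(\xi\,|\,\gamma^{-1})\leq r\},\qquad S_\gamma=\gamma\Lambda_\gamma .
$$
The sets $S_\gamma$ are the usual shadows in a hyperbolic group, and they have the following standard properties (see \cite{Co}).

\begin{itemize}
\item[(S1)] The shadows $S_\gamma$ with $|\gamma|=R$ have multiplicity bounded independently of $R$.
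\item[(S2)] Let $(\gamma_j)$ be a geodesic ray from $1$ to $\xi$. Then $B(\xi,ce^{-\epsilon j})\subset S_{\gamma_j}$, and $S_{\gamma_jw}\subset B(\xi,C_we^{-\epsilon j})$ for every $w\in\Gamma$. The positive constants $c$ and $C_w$ do not depend on $\xi$ or $j$.
\end{itemize}

By Theorem \ref{KT} and compactness, $\tau(\xi,U(\gamma^{-1}))$ has a positive lower bound when $\xi\in\Lambda_\gamma$ and $|\gamma|$ is large. So (\ref{J}) yields
\begin{equation}\label{Jsh}
J(\gamma,\xi)\asymp e^{\ell(\gamma)}\qquad(\xi\in\Lambda_\gamma),
\end{equation}
where $\asymp$ means equality up to bounded factors. In particular $J(\gamma_j^{-1},\xi)\to0$ along a geodesic ray $(\gamma_j)$ from $1$ to $\xi$.

\section{Polynomial convexity of the limit set}\label{convex}

View $\Lambda$ as a compact subset of the space $\C^{2p}$ of $p\times2$ matrices. Its polynomial hull $\widehat\Lambda$ is the set of $Z$ such that $|P(Z)|\leq\max_\Lambda|P|$ for all holomorphic polynomials $P$. Put $K=\widehat\Lambda\setminus\Lambda$.

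\begin{lemma}\label{hull}
The set $K$ is a closed $\Gamma$-invariant subset of $D$, and $\Gamma\backslash K$ is compact.
\end{lemma}

\begin{proof}
A point $Z\in\widehat\Lambda$ is a convex combination of points $\xi_i\in\Lambda$ with positive weights. If $Z\notin D$, then $|Zv|=1$ for some unit vector $v$. The unit vectors $\xi_iv$ are then all equal, so $Z\in\Lambda$ by Lemma \ref{fib}. Thus $K=\widehat\Lambda\cap D$. If $P$ is a polynomial and $\gamma\in\Gamma$, then $P\circ\gamma$ is a uniform limit of polynomials on $\overline D$. So $K$ is invariant.

The function $\Delta(Z)=\det(I-Z^*Z)$ vanishes on $\partial D$, so it has a maximum on each orbit in $D$. It satisfies $\Delta(gZ)=\Delta(Z)\,|\det(cZ+d)|^{-2}$. Hence each orbit in $K$ meets the compact set
$$
K_0=\Bigl\{Z\in\widehat\Lambda\ \Big|\ |\det(cZ+d)|\geq1\text{ for all }\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma\Bigr\}.
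$$
By the remark following (\ref{Jsh}), $K_0$ contains no point of $\Lambda$. So $K_0\subset K$.
\end{proof}

We need two classical theorems.

\smallskip
\noindent - (Grauert \cite{Gr}) A complex manifold is Stein if it has no compact analytic subset of positive dimension and admits a smooth exhaustion function which is strictly plurisubharmonic outside a compact set.

\noindent - (Rossi \cite{Ro}) If $B$ is an open ball whose closure misses $\Lambda$, then $\widehat\Lambda\cap B$ lies in the polynomial hull of $\widehat\Lambda\cap\partial B$.

\begin{theorem}\label{pc}
The limit set $\Lambda$ is polynomially convex.
\end{theorem}

\begin{proof}
Suppose that $K\neq\emptyset$. Let $W_0$ be a relatively compact open neighbourhood of $\Gamma\backslash K$ in $Y$, and let $C\subset D$ be a compact set with image $\partial W_0$. Since $C$ misses $\widehat\Lambda$, there are finitely many polynomials $P_i$ and an $\epsilon_0>0$ such that the strictly plurisubharmonic function
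$$
\psi(Z)=\sum_i|P_i(Z)|^2+\epsilon_0\tr Z^*Z
$$
is less than $1$ on $\widehat\Lambda$ and greater than $1$ on $C$. Take a smooth convex function $\chi$ which vanishes on $(-\infty,1]$ and has positive derivative on $(1,\infty)$. Set
$$
h=\sum_{\gamma\in\Gamma}\chi\circ\psi\circ\gamma .
$$
The translates of a compact subset of $D$ accumulate only on $\Lambda$, and $\chi\circ\psi$ vanishes near $\Lambda$. So the sum is locally finite, and it defines a smooth function $h\geq0$ on $Y$. This function is zero on $\Gamma\backslash K$, positive on $\partial W_0$, and strictly plurisubharmonic wherever it is positive.

Choose $0<\epsilon_1<\min_{\partial W_0}h$ and let $W=W_0\cap\{h<\epsilon_1\}$. The function $(\epsilon_1-h)^{-1}$ exhausts $W$ and is strictly plurisubharmonic outside a compact set. By Proposition \ref{pont} and Grauert's theorem, $W$ is Stein. It therefore carries a smooth strictly plurisubharmonic function.

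Let $\varphi$ be the lift of this function to a neighbourhood of $K$. By Lemma \ref{hull}, $\varphi|_K$ has a maximum at some point $Z_0$. Taylor's formula gives a holomorphic quadratic polynomial $Q$, with $Q(Z_0)=0$, and a $c>0$ such that
$$
\varphi(Z)\geq\varphi(Z_0)+\operatorname{Re}Q(Z)+c\,\|Z-Z_0\|^2
$$
on the closure of a small ball $B$ centred at $Z_0$. Then $|e^Q|<1$ on $\widehat\Lambda\cap\partial B$, whereas $e^{Q(Z_0)}=1$. This contradicts Rossi's theorem.
\end{proof}

\section{Construction of a holomorphic form and of a divergent series}\label{series}

Let $z(Z)=Ze_1\in\C^p$ be the first column of $Z$. Choose a smooth $(2p-1)$-form $\beta$ on $\C^p$ such that $d\beta$ has integral $1$ and support in $\{|z|<\frac12\}$. By Theorem \ref{pc}, $\Lambda$ has a Stein neighbourhood $\mathcal U$ in $\C^{2p}$ on which $|z|>\frac12$. The form $z^*\beta$ is closed on $\mathcal U$. On a Stein manifold, every complex de Rham class contains a holomorphic form (see \cite{Ho}). Hence
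\begin{equation}\label{hol}
z^*\beta=\varpi+d\alpha\quad\text{on }\mathcal U,
\end{equation}
where $\varpi$ is a \emph{holomorphic} $(2p-1)$-form. After shrinking $\mathcal U$, we may assume that $\varpi$ is bounded.

The product of the $2p$ numbers (\ref{sing}) is comparable to $e^{-(p+2)\ell}$, and the smallest of them is comparable to $e^{-2\mu_1}=e^{-\ell-\kappa}$. The pull-back of a form of type $(2p-1,0)$ is controlled by the product of the $2p-1$ largest complex singular values. So, on a fixed compact subset of $D$ and for large $|\gamma|$,
\begin{equation}\label{pull}
|\gamma^*\varpi|\leq C\,e^{-(p+1)\ell(\gamma)+\kappa(\gamma)} .
\end{equation}

The negative planes containing a given negative line form a ball. There is thus a smooth $\Gamma$-equivariant map $\Phi:X\to D$ with $L\subset\Phi(L)$ for all $L\in X$. Since $\Gamma\backslash X$ is compact, $\Phi$ sends the complement of a compact set into $\mathcal U$. So $\Phi^*z^*d\beta$ has compact support.

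The map $[x:v]\mapsto[v]$ makes $X$ a bundle of open balls over $P_1(\C)$. On the fibre over $[e_1]$, the condition $L\subset\Phi(L)$ says that $z\circ\Phi$ is the map $[x:e_1]\mapsto x$. Hence $\Phi^*z^*d\beta$ has integral $1$ on that fibre, and it represents the Thom class. The invariant symplectic form $\omega$ of $X$ restricts to an area form on the zero section. It follows that
$$
I=\int_X\Phi^*z^*d\beta\wedge\omega\neq0 .
$$

Let $\chi$ be a compactly supported smooth function on $X$ with $\sum_\gamma\chi\circ\gamma^{-1}=1$, and put $\chi_R=\sum_{|\gamma|\leq R}\chi\circ\gamma^{-1}$. For large $R$, the supports of all the terms with $|\gamma|>R$ lie in $\Phi^{-1}(\mathcal U)$. Stokes' theorem and (\ref{hol}) then give
$$
I=-\int_Xd\chi_R\wedge\Phi^*z^*\beta\wedge\omega=-\int_Xd\chi_R\wedge\Phi^*\varpi\wedge\omega .
$$
Now $d\chi_R=-\sum_{|\gamma|>R}d(\chi\circ\gamma^{-1})$. By equivariance and (\ref{pull}),
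$$
|I|\leq\sum_{|\gamma|>R}\int_X\bigl|d\chi\wedge\Phi^*\gamma^*\varpi\wedge\omega\bigr|
\leq C'\sum_{|\gamma|>R}e^{-(p+1)\ell(\gamma)+\kappa(\gamma)},
$$
with $C'$ independent of $R$. The tails of this series do not tend to zero, and we have proved:

\begin{prop}\label{div}
The series $\displaystyle\sum_{\gamma\in\Gamma}e^{-(p+1)\ell(\gamma)+\kappa(\gamma)}$ diverges.
\end{prop}

\section{Comparison of two measures on the limit set}\label{measures}

Let $\mathcal N$ be the set of null vectors of Euclidean norm $1$, with its $U(p)\times U(2)$-invariant probability measure $m$. The null cone carries a $U(p,2)$-invariant measure, homogeneous of degree $2(p+2)-2$. So the map $y\mapsto gy/\|gy\|$ of $\mathcal N$ has Jacobian $\|gy\|^{-(2p+2)}$. Lemma \ref{fib} gives a continuous equivariant map $\pi:\mathcal N\to\Lambda$ with $y\in\pi(y)$. Our first measure is $\nu=\pi_*m$.

\begin{lemma}\label{vol}
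If $r$ is large enough, there is a $c>0$ such that
$$
\nu(S_\gamma)\geq c\,e^{-(p+1)\ell(\gamma)+(p-1)\kappa(\gamma)}\qquad(\gamma\in\Gamma).
$$
\end{lemma}

\begin{proof}
Write $\gamma=k\,a_\mu k'$ and $k'y=(x,v)$. Let $\mathcal N_\gamma\subset\mathcal N$ be defined by
$$
|x_1+v_1|\leq e^{-\kappa(\gamma)},\qquad|x_2+v_2|\geq1 .
$$
At the point $(x,v)=(f_2,e_2)/\sqrt2$, the function $x_1+v_1:\mathcal N\to\C$ vanishes and is a submersion, and $|x_2+v_2|>1$. So $m(\mathcal N_\gamma)\geq c_1e^{-2\kappa(\gamma)}$. On $\mathcal N_\gamma$ we have
$$
\|\gamma y\|\leq e^{\mu_1}|x_1+v_1|+e^{\mu_2}\leq2e^{\mu_2}.
$$

The function $x_2+v_2$ vanishes on $U(\gamma^{-1})$. Hence, for $y\in\mathcal N_\gamma$, the plane $\pi(y)$ stays at a definite distance from $U(\gamma^{-1})$. By Theorem \ref{KT}, the Gromov products $(\pi(y)\,|\,\gamma^{-1})$ are then bounded independently of $y$ and $\gamma$. So $\pi(\mathcal N_\gamma)\subset\Lambda_\gamma$ for large $r$, and $\nu(S_\gamma)\geq c\,e^{-2\kappa-(2p+2)\mu_2}$. It remains to substitute $2\mu_2=\ell-\kappa$.
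\end{proof}

Let $\delta$ be the critical exponent of the series $\sum_\gamma e^{-s\ell(\gamma)}$. Our second measure is a Patterson--Sullivan measure of the Anosov group $\Gamma$ \cite{DK,CZZ}. This is a probability measure $\nu_0$ on $\Lambda$ such that
$$
\nu_0(\gamma B)=\int_BJ(\gamma,\xi)^{-\delta}\,d\nu_0(\xi)
$$
for all $\gamma\in\Gamma$ and all Borel sets $B$. It is not a Dirac mass, and the complement of $\Lambda_\gamma$ has small diameter when $r$ is large. We fix $r$ so that Lemma \ref{vol} holds and $\nu_0(\Lambda_\gamma)$ has a positive lower bound. Then (\ref{Jsh}) gives
\begin{equation}\label{shadow}
\nu_0(S_\gamma)\asymp e^{-\delta\ell(\gamma)} .
\end{equation}
By (S2), for each fixed $T>0$ we get
\begin{equation}\label{balls}
\nu_0\bigl(B(\xi,Te^{-\epsilon j})\bigr)\asymp e^{-\delta\ell(\gamma_j)},
\end{equation}
uniformly in $j$ and in the geodesic ray $(\gamma_j)$ from $1$ to $\xi$. In particular $\nu_0$ is doubling.

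\begin{lemma}\label{delta}
If $p\geq3$, then $\delta\geq p+1$.
\end{lemma}

\begin{proof}
Suppose that $\delta<p+1$. Since $\ell(\gamma)$ grows at least linearly with $|\gamma|$, the sums $a_R=\sum_{|\gamma|=R}e^{-(p+1)\ell(\gamma)}$ decay exponentially. H\"older's inequality gives
$$
\sum_{|\gamma|=R}e^{-(p+1)\ell+\kappa}\leq a_R^{\frac{p-2}{p-1}}
\Bigl(\sum_{|\gamma|=R}e^{-(p+1)\ell+(p-1)\kappa}\Bigr)^{\frac1{p-1}} .
$$
The last factor is bounded, by Lemma \ref{vol} and (S1). As $p>2$, the right-hand side is summable in $R$. This contradicts Proposition \ref{div}.
\end{proof}

\begin{prop}\label{bdd}
If $p\geq3$, then $\kappa=\mu_1-\mu_2$ is bounded on $\Gamma$.
\end{prop}

\begin{proof}
Lemmas \ref{vol} and \ref{delta}, together with (\ref{shadow}), show that
\begin{equation}\label{ratio}
e^{(p-1)\kappa(\gamma)}\leq C\,\frac{\nu(S_\gamma)}{\nu_0(S_\gamma)}\qquad(\gamma\in\Gamma).
\end{equation}
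Lebesgue's differentiation theorem holds for the doubling measure $\nu_0$ (see \cite{He}). It provides a point $\xi\in\Lambda$ and a finite number $F$ such that the total variation of $\nu-F\nu_0$ on $B(\xi,t)$ is $o\bigl(\nu_0(B(\xi,t))\bigr)$ as $t\to0$.

Let $(\gamma_j)$ be a geodesic ray from $1$ to $\xi$, and fix $w\in\Gamma$. By (S2), (\ref{shadow}) and (\ref{balls}), the shadow $S_{\gamma_jw}$ lies in $B(\xi,C_we^{-\epsilon j})$ and carries a proportion of its $\nu_0$-measure which is bounded below independently of $j$. Therefore $\nu(S_{\gamma_jw})/\nu_0(S_{\gamma_jw})\to F$. By (\ref{ratio}),
$$
\limsup_{j\to\infty}\kappa(\gamma_jw)\leq C_0,
$$
where $C_0$ \emph{does not depend on $w$}. Along a subsequence, $\gamma_j^{-1}$ tends to a point $\eta\in\Lambda$. Passing to the limit in (\ref{weyl}), we obtain
$$
\kappa(w)\leq2C_0-\log\tau\bigl(U(w),\eta\bigr)
$$
for every $w\in\Gamma$ with $\mu_2(w)>0$.

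Suppose that $\kappa(w_i)\to\infty$. We may assume that $w_i$ tends to some $\zeta\in\Lambda$. After multiplying the $w_i$ on the left by a fixed element of $\Gamma$, we may also assume that $\zeta\neq\eta$. Then $\tau(U(w_i),\eta)\to\tau(\zeta,\eta)>0$, which contradicts the last inequality.
\end{proof}

\section{Compact manifolds with complete Ricci-type connections}\label{final}

\begin{lemma}\label{irr}
If $p\geq3$, every subgroup of finite index in $\Gamma$ acts irreducibly on $V$.
\end{lemma}

\begin{proof}
Such a subgroup satisfies the same hypotheses as $\Gamma$, so it is enough to treat $\Gamma$. Let $W$ be a proper nonzero invariant subspace. It is not negative definite, since $P(W)$ would then be a compact invariant subset of $X$.

Suppose that $W$ is not positive definite either, so that it contains a null line. The planes $\xi\in\Lambda$ with $\xi\cap W\neq0$ form a closed invariant set, and so do those with $\xi\subset W$. By minimality and Lemma \ref{fib}, the first set is $\Lambda$ and the second is empty. The space of null lines of $W$ is therefore homeomorphic to $\Lambda\cong S^{2p-1}$. This space has dimension at most $2$ if $W$ is semidefinite, and dimension $2\dim_\C W-3$ otherwise. So $W$ is a hyperplane.

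Thus every proper nonzero invariant subspace is positive definite or a hyperplane. Since $W$ and $W^\perp$ are not both positive definite, one of them is a hyperplane and the other a positive line. The hyperplane has signature $(p-1,2)$, so its null lines form $(S^{2p-3}\times S^3)/S^1$. This space has nonzero $\pi_2$ and cannot be $S^{2p-1}$.
\end{proof}

\begin{theorem}\label{rigid}
Let $p\geq3$ and let $\overline\Gamma\subset PU(p,2)$ be a discrete subgroup acting properly and cocompactly on $X_{p,2}$. Then $p=2m$ is even, and $\overline\Gamma$ is conjugate to a uniform lattice of $PSp(m,1)$.
\end{theorem}

\begin{proof}
Let $H$ be the identity component of the real Zariski closure of the preimage of $\overline\Gamma$ in $SU(p,2)$. Choose a torsion free subgroup $\Gamma\subset H$ of finite index in this preimage. By Lemma \ref{irr}, $H$ acts irreducibly on $V$. So it is reductive, and its centre consists of scalars of determinant one. Hence $H$ is semisimple. It is not compact, since $\Gamma$ is infinite.

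Apply Proposition \ref{bdd} to the powers of an element $\gamma\in\Gamma$. It shows that the logarithms of the moduli of the eigenvalues of $\gamma$ have the form
\begin{equation}\label{wall}
(s,s,0,\dots,0,-s,-s).
\end{equation}
By a theorem of Benoist \cite{Be}, the closed cone generated by the Jordan projections of a Zariski dense subgroup of $H$ has nonempty interior in a Cartan subspace of $H$. In a Cartan subspace of $SU(p,2)$, the elements with spectrum (\ref{wall}) fill only two lines. So $H$ has real rank one, and its Cartan subspace is spanned by such an element.

It follows that $\mu_2$ is a proper function on $H$, and hence that $H$ acts properly on $X$. Its orbits are closed and have compact stabilizers, so $\Gamma\backslash H$ is compact. Since $\partial\Gamma\cong S^{2p-1}$, the symmetric space of $H$ has dimension $2p$. The noncompact simple ideal of the Lie algebra of $H$ is therefore one of
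$$
so(2p,1),\qquad su(p,1),\qquad sp(m,1)\ \ (p=2m),\qquad f_{4(-20)}\ \ (p=8).
$$
As a module over this ideal, $V$ is a multiple of one nontrivial irreducible module, whose dimension must divide $p+2$. In the first and last cases the smallest dimensions, $2p+1$ and $26$, are too large. For $su(p,1)$ the dimension is $p+1$ or at least $p(p+1)/2>p+2$. So the ideal is $sp(m,1)$, and $V$ is its standard module, of dimension $p+2$. By Schur's lemma, $H$ has no compact factor and its invariant Hermitian form is unique up to a real multiple. Thus $H$ is conjugate to $Sp(m,1)$ in $U(p,2)$.

Finally, $\overline\Gamma$ normalizes $H$. An element of $U(p,2)$ normalizing $Sp(m,1)$ multiplies the invariant complex symplectic form by a scalar of modulus one, so it lies in $U(1)\cdot Sp(m,1)$. Hence $\overline\Gamma\subset PSp(m,1)$ after conjugation.
\end{proof}

\begin{theorem}\label{class}
Let $(M,\omega)$ be a compact connected symplectic manifold of dimension $2n\geq4$, with a complete non-flat connection $\nabla$ of Ricci-type. Up to a constant factor in $\omega$, $(M,\omega,\nabla)$ is one of the following locally symmetric spaces:
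\begin{itemize}
\item[(i)] $P_n(\C)$;
\item[(ii)] the quotient of the ball by a torsion free uniform lattice of $PU(n,1)$;
\item[(iii)] for $n=2m+1\geq5$, the quotient of $X_{2m,2}$ by a torsion free uniform lattice of $PSp(m,1)$, that is, the twistor space of a compact quaternionic hyperbolic manifold;
\item[(iv)] for $n=3$, the quotient of $X_{2,2}$ by a freely acting discrete subgroup of $PU(2,2)\cong PSO_0(4,2)$ which acts cocompactly on a convex spacelike hypersurface of $5$-dimensional anti-de Sitter space.
\end{itemize}
Conversely, all these spaces are compact, complete, non-flat and of Ricci-type.
\end{theorem}

\begin{proof}
By Proposition \ref{model}, $M=\overline\Gamma\backslash X_{p,q}$, where $\overline\Gamma\subset PU(p,q)$ acts freely. If $p=0$, then $\overline\Gamma$ is trivial, because every complex projective transformation has a fixed point. If $q=1$, we are in case (ii). Otherwise $q=2$ and $p\geq2$, by Section \ref{limit}. For $p=2$, case (iv) and its converse are \cite[Theorem 1.12]{KT}.

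For $p\geq3$ we apply Theorem \ref{rigid}. The space $X_{2m,2}$ fibres over quaternionic hyperbolic space with fibre $P_1(\C)$. An element of finite order of $PSp(m,1)$ fixes a point of the base, and hence a point of the fibre above it. So a uniform lattice acts freely exactly when it is torsion free, and the quotient is compact. The spaces $X_{p,q}$ are non-flat symmetric spaces of Ricci-type \cite[Section 7]{CGS}, which completes the converse.
\end{proof}

Proposition \ref{pont}, Theorem \ref{rigid} and the standard examples also give Kobayashi's conjecture for these spaces.

\begin{corollary}
The space $X_{p,q}$ has a compact quotient if and only if $p=0$, or $q=1$, or $q=2$ and $p$ is even.
\end{corollary}

\begin{corollary}
Let $(M,\omega,\nabla)$ and $(M',\omega',\nabla')$ be compact connected symplectic manifolds of the same dimension $2n$, with $n\geq2$ and $n\neq3$, endowed with complete Ricci-type connections. Assume that $\nabla$ is not flat. Assume also either that $\nabla'$ is not flat and $\pi_1(M)\cong\pi_1(M')$, or that $M$ and $M'$ are homotopy equivalent. Then there is an affine diffeomorphism $\phi:M\to M'$ such that $\phi^*\omega'$ is a constant multiple of $\omega$.
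\end{corollary}

\begin{proof}
The manifolds (i)--(iii) have nonzero Euler characteristic, by Hirzebruch proportionality. A compact complete flat affine manifold has Euler characteristic zero \cite{KoS}. So the second hypothesis implies the first.

In cases (i), (ii) and (iii), the fundamental group has cohomological dimension $0$, $2n$ and $2n-2$ respectively. Hence $M$ and $M'$ fall under the same case. In cases (ii) and (iii), Mostow's theorem \cite{Mo} conjugates the two lattices by an isometry of complex or quaternionic hyperbolic space. An isometry of the former is affine and preserves $\omega$ up to sign. An isometry of the latter belongs to $PSp(m,1)$, and so acts on $X_{2m,2}$ preserving $\omega$ and $\nabla$.
\end{proof}

\end{document}
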